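\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[The metric Peixoto problem for flows with holes]{The metric Peixoto problem for surface flows with holes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Morse--Smale vector fields are open and dense on every closed orientable surface. The metric Peixoto problem asks where they also have full measure. We solve it, in every genus, for flows that have a sink, a source or a closed orbit. If $V$ is any $C^1$ vector field with nondegenerate zeros on a closed Riemann surface, then for almost every $\theta$ the rotated field $e^{i\theta}V$ is either Morse--Smale or minimal. The same dichotomy holds for the directional foliations of every closed dilation surface. Thus Cherry flows, Denjoy flows and transversally Cantor attractors occur only for a null set of angles. One step of the proof resembles the holes-removal surgery that Dai and Sun used for the $abc$-problem for Gabor systems. Squeezing out the holes of a recurrent set produces a multivalued first integral. After the angle is complexified, this first integral forces one of countably many trace identities, and each of these holds only on a null set.
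\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $S$ be a closed connected oriented surface. An orbit of a flow on $S$ is {\em nontrivially recurrent} if it is neither a point nor closed, and lies in its own $\omega$-limit set or $\alpha$-limit set. A vector field is {\em Morse--Smale} if its zeros and closed orbits are hyperbolic and finite in number, it has no saddle connection, and every limit set is a zero or a closed orbit. Peixoto proved that Morse--Smale fields are open and dense \cite{peixoto}.

\smallskip

An open dense set may have small measure. The {\em metric Peixoto problem} is to decide where Morse--Smale fields occur for almost every parameter of a generic family, which is the notion of typicality in Palis' program \cite{palis}. They do not have full measure among fields without zeros on the torus, by the work of Arnold and Herman \cite{arnold61, herman}. The flows responsible for this failure are minimal. A flow with a sink is not minimal, but it can still have nontrivial recurrence outside the basin of the sink, as Cherry showed \cite{cherry}. Can this happen for a set of parameters of positive measure?

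\smallskip

On the torus, a negative answer is known for several classes of Cherry flows and of circle maps with a flat interval \cite{boyd, swiatek, veerman}. These results depend on the rotation number and on expansion or distortion estimates. For injective piecewise contractions with any number of branches, almost sure periodicity is due to Nogueira, Pires and Rosales \cite{npr}. To our knowledge, the question has remained open for general flows in higher genus, where the return maps both expand and contract and the Denjoy inequality is not available.

\smallskip

The same question arises for dilation surfaces, whose return maps are affine interval exchanges. It is conjectured that almost every direction on a dilation surface with nontrivial linear holonomy is Morse--Smale. Results in this direction are known for a special surface of genus two \cite{bfg} and for tori with two singular points \cite{ghazouani}; see \cite{kachkachi} for another low-complexity family. One obstacle is the existence of transversally Cantor limit sets. In genus at least two, these occur over almost every underlying interval exchange \cite{mmy}.

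\smallskip

A related picture appears in the solution of the $abc$-problem for Gabor systems by Dai and Sun \cite{daisun}. They study the maximal invariant set of a piecewise translation with a black hole. When that set is nonempty, they squeeze out its holes by a monotone function $Y$, which turns the map into a rotation. They also show that, for $a/b$ irrational, a nonempty invariant set forces one of countably many linear relations among the parameters $a,b,c$. So the set is empty for almost all parameters.

Our argument for nonlinear flows in any genus has a similar outline. Here the function $Y$ is built from an invariant measure, and the relations are equations $\operatorname{tr}^2=4$ in a holomorphic family of Kleinian groups. The outcome is that, for almost every parameter, no nontrivially recurrent orbit avoids an open set. This answers the question above. It also proves the conjecture on dilation surfaces outside the set of minimal directions. We do not determine the measure of the set of minimal parameters.

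\smallskip

Several ideas are borrowed. Invariant measures and their homology classes are used as in Schwartzman \cite{schwartzman} and Katok \cite{katok}, and rotated vector fields go back to Duff \cite{duff}. Complexifying a rotation parameter to obtain Riemann surfaces is Arnold's construction of the complex rotation number \cite{arnold83, buffgoncharuk}. The fact that a holomorphic disc in Teichm\"uller space almost never ends at a cusp is due to Shiga \cite{shiga}. The one deep result that we quote is Theorem \ref{tbb.thm}, due to Thurston, Bonahon and Brock.

\smallskip

Section \ref{main.section} states the main theorems. Section \ref{surgery.section} constructs the holes-removal surgery, and Section \ref{short.section} uses it to find short curves that avoid a hole. The main theorems are proved in Sections \ref{trivial.section} and \ref{ms.section}. Appendix \ref{pl.appendix} applies them to piecewise linear transformations with black holes.

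\smallskip

Throughout, $G$ is the genus of $S$, and $S$ carries a complex structure, so that tangent vectors can be multiplied by $e^{i\theta}$. Angles are taken modulo $2\pi$, and a null set is a set of Lebesgue measure zero. We write $\ell_X(\gamma)$ for the geodesic length of a curve $\gamma$ on a hyperbolic surface $X$, and $\gamma\cdot h$ and $i(\cdot,\cdot)$ for algebraic and geometric intersection numbers. The positive constants $C$ and $c$ may change from line to line.

\section{Main Theorems}\label{main.section}

We treat two kinds of direction fields $V$ at once. Each is defined on $M=S\setminus Z$, where $Z$ is finite.

\begin{itemize}
\item[(V)] $V$ is a $C^1$ vector field on $S$ whose zeros are nondegenerate, and $Z$ is the set of its zeros.
\item[(D)] $S$ is a {\em dilation surface}, that is, it is glued from finitely many plane polygons by maps $z\mapsto az+b$ with $a>0$ between pairs of sides. Here $Z$ is the set of vertices and $V$ is the positive horizontal direction.
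\end{itemize}

Put $V_\theta=e^{i\theta}V$. In case (D) every point of $Z$ is called a saddle and counts as a hyperbolic zero, so the definition of Morse--Smale applies to both cases. We call $V_\theta$ {\em minimal} if it has no sink or source and every half-orbit that does not tend to a saddle is dense.

A {\em hole} is a nonempty open set $H\subset S$. The {\em maximal invariant set} ${\mathcal S}_\theta(H)$ is the union of the orbits of $V_\theta$ that do not meet $H$. Our first theorem says that recurrence in these sets is almost surely trivial.

\begin{thm}\label{main1}
Let $V$ be of type {\rm (V)} or {\rm (D)}. For almost every $\theta$, there is no hole $H$ for which ${\mathcal S}_\theta(H)$ contains a nontrivially recurrent orbit.
\end{thm}

For vector fields this leads to the following dichotomy.

\begin{thm}\label{main2}
Let $V$ be a $C^1$ vector field on $S$ with nondegenerate zeros.
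\begin{itemize}
\item[(I)] For almost every $\theta$, the field $V_\theta$ is Morse--Smale or minimal.
\item[(II)] If some zero of $V$ is not a saddle, then $V_\theta$ is Morse--Smale for almost every $\theta$.
\end{itemize}
\end{thm}

No condition is placed on the eigenvalues of the saddles. The hypothesis in (II) cannot be dropped: the gradient field of a harmonic one-form with simple zeros has only saddles, and almost all of its rotations are minimal. Conclusion (I) also has content on the torus without zeros. There $C^1$ Denjoy counterexamples exist, but they occupy a null set in every rotated family.

\smallskip

From Theorem \ref{main2} we obtain the answer to the metric Peixoto problem for flows with holes.

\begin{thm}\label{main3}
Let $1\le r\le\infty$ and $k\ge1$. The $C^r$ families $(V^a)_{a\in[0,1]^k}$ of vector fields on $S$ with the following property form a residual set.
\begin{itemize}
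\item[(III)] For almost every $a$, if $V^a$ has a hyperbolic sink, source or closed orbit, then $V^a$ is Morse--Smale.
\end{itemize}
\end{thm}

Every Morse--Smale field has a sink, a source or a closed orbit. So the condition in (III) characterizes Morse--Smale fields up to a null set of parameters.

\begin{thm}\label{main4}
Let $S$ be a dilation surface.
\begin{itemize}
\item[(IV)] Almost every direction on $S$ is Morse--Smale or minimal. In particular, almost every direction that has a closed leaf is Morse--Smale.
\end{itemize}
\end{thm}

The proof of Theorem \ref{main1} has three steps. A recurrent orbit that avoids $H$ gives a multivalued H\"older first integral $Y$ which is locally constant on $H$ (Theorem \ref{surgery.thm}). We then mark two points in $H$ and deform the complex structure so that the orbits of $V_\theta$ become short. Level curves of a smoothing of $Y$ become short too, and they do not cross a circle around the marked points (Theorem \ref{short.thm}). Finally, the deformations for different $\theta$ are the radii of a single holomorphic disc in Teichm\"uller space. Short curves of this kind force a cusp at the end of the radius, and almost no radius ends at a cusp.

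\section{Holes-Removal Surgery for Recurrent Orbits}\label{surgery.section}

This section constructs the function $Y$. There is no nontrivial recurrence on the sphere, so we assume $G\ge1$ whenever a nontrivially recurrent orbit is present.

We first fix a metric. Choose holomorphic coordinates $\xi$ on disjoint discs $\{|\xi|<2\}$ centered at the points of $Z$. In case (D), let $z$ be a developing coordinate centered at the vertex. Then $\log z$ identifies a punctured neighborhood with an end of a cylinder $\C/(b+2\pi in)\Z$, where $b\in\R$ and $n\ge1$, and we take $\log\xi$ to be an affine function of $\log z$. Give $M$ a smooth conformal metric that equals $|d\xi|/|\xi|$ where $0<|\xi|\le1$. It is complete and has bounded geometry. Let $dA$ be its area element. Define the {\em depth} $\eta$ to be $\log(1/|\xi|)$ where $|\xi|\le1$, and zero elsewhere.

Rescale $V$ to have unit length, which does not change its orbits, and let $\varphi^t_\theta$ be the flow of $V_\theta$. We have
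\begin{equation}\label{lipschitz.eq}
\sup_M|\nabla V|<\infty.
\end{equation}
Indeed, near a nondegenerate zero of $v(\xi)\partial_\xi$, the angle of the field in the flat coordinate $\log\xi$ is $\arg(v/\xi)$. Its gradient is $O(1+|\xi||Dv|/|v|)=O(1)$. In case (D) the angle is $-\arg z$ plus a constant.

By \eqref{lipschitz.eq} there is $r_0>0$ such that the flow boxes
$$\Psi_z(s,t)=\varphi_\theta^t\big(\varphi^s_{\theta+\pi/2}(z)\big),\qquad |s|,|t|\le r_0,$$
are $C^1$ embeddings, with bi-Lipschitz bounds that are uniform in $z\in M$ and in $\theta$. For $r\le r_0$ put $I(z,r)=\Psi_z([-r,r]\times\{0\})$.

A {\em surgery measure} for $\theta$ is a nonzero $\varphi_\theta$-invariant Radon measure $m$ on $M$ that gives zero mass to each orbit and satisfies
\begin{equation}\label{closed.eq}
\int_M V_\theta f\,dm=0
\end{equation}
for all smooth $f$ on $S$ that are locally constant near $Z$. In a flow box, $m=\mu\otimes dt$, where the transverse measure $\mu$ is invariant under holonomy and has no atoms. Define
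\begin{equation}\label{y.def}
Y(\Psi_z(s,t))=\int_0^s d\mu .
\end{equation}
These local functions differ by constants, so they define a continuous multivalued function $Y$ on $M$. It is constant along orbits, nondecreasing in the direction $iV_\theta$, and locally constant off the support of $m$. We call this the holes-removal surgery, a name taken from \cite{daisun}.

If $f$ equals one near $p\in Z$ and vanishes outside the coordinate disc of $p$, then the integral in \eqref{closed.eq} equals $\int df\wedge dY$. Up to sign, this is the period of $Y$ around $p$. Hence that period is zero, and the periods of $Y$ define a homomorphism
$$\chi_m:H_1(S;\Z)\to\R.$$

\begin{thm}\label{surgery.thm}
Put $\kappa=1/(4G)$. There is a null set $E_1$ with the following property. Let $\theta\notin E_1$, and let $K$ be the closure in $M$ of a nonclosed orbit of $V_\theta$ that lies in its own $\omega$-limit set. Then there is a surgery measure $m$ supported in $K$ such that
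\begin{itemize}
\item[(i)] $\chi_m\ne0$;
\item[(ii)] $\mu(I(z,r))\le Cr^\kappa$ for all small $r$, uniformly in $z\in M$;
\item[(iii)] $m(M)<\infty$.
\end{itemize}
\end{thm}

The proof needs four lemmas. The first two are standard.

\begin{lem}\label{ks.lem}
There is a null set $E_0$ such that, for $\theta\notin E_0$, all zeros and closed orbits of $V_\theta$ are hyperbolic and there is no saddle connection.
\end{lem}

\begin{lem}\label{passage.lem}
Let $\theta\notin E_0$. For a large integer $k_0$, let $U$ be the union of the punctured discs $\{\eta>k_0\}$ around the saddles, and put $A_k=U\cap\{k\le\eta\le k+1\}$. There are constants $C,c$ and finitely many points $z_j\in M$ with the following properties.
\begin{itemize}
\item[(i)] An orbit segment in $U$ spends time at most $C$ in each $A_k$.
\item[(ii)] Only finitely many orbits have a half-orbit in $U$.
\item[(iii)] For large $k$, every orbit segment in $\overline U$ that runs from $\{\eta=k_0\}$ to $A_k$ meets one of the arcs $I(z_j,Ce^{-ck})$.
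\end{itemize}
\end{lem}

\begin{lem}\label{measure.lem}
If $\theta\notin E_0$ and $K$ is as in Theorem \ref{surgery.thm}, then $K$ contains no closed orbit and supports a surgery measure.
\end{lem}

Choose smooth closed one-forms $\beta_1,\dots,\beta_{2G}$ on $S$ that represent a basis of $H^1(S;\Z)$ and vanish where $\eta>1$. For $h\in H_1(S;\Z)$ put $\|h\|=\max_j|\int_h\beta_j|$. A closed piecewise $C^1$ curve in $M$ is {\em $\delta$-tangent} to $V_\theta$ if its velocity always makes an angle at most $\delta$ with $V_\theta$.

\begin{lem}\label{return.lem}
Let $m$ be given by Lemma \ref{measure.lem}. There are constants $C_0$ and $C$ with the following property. If $I=I(z,r)$ and $\mu(I)>0$, then there is a closed curve, $C_0r$-tangent to $V_\theta$, whose class $h$ satisfies
$$\chi_m(h)\ne0\quad\text{and}\quad\|h\|\le C\big(1+1/\mu(I)\big).$$
\end{lem}

\subsection{Regularity of the surgery}
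We first deduce the theorem from the lemmas.

\begin{proof}[Proof of Theorem \ref{surgery.thm}]
For $h\in H_1(S;\Z)$ and $0<\delta<1$, let $B(h,\delta)$ be the set of angles $\theta$ with two properties: $h$ is represented by a curve $\delta$-tangent to $V_\theta$, and $\chi_m(h)\ne0$ for some surgery measure $m$ for $\theta$.

Suppose that an interval of length one contains points $\theta_1<\theta_2<\theta_3$ of $B(h,\delta)$ whose consecutive differences exceed $\delta$. Let $m$ be any surgery measure for $\theta_2$, and let $Y$ be its function \eqref{y.def}. The curve belonging to $\theta_1$ makes angles in $(-\pi,0)$ with $V_{\theta_2}$. So $Y$ is nonincreasing along it, and $\chi_m(h)\le0$. In the same way, the curve belonging to $\theta_3$ gives $\chi_m(h)\ge0$. This contradicts $\theta_2\in B(h,\delta)$.

Thus the part of $B(h,\delta)$ in any interval of length one is covered by two intervals of length $2\delta$, and $B(h,\delta)$ has outer measure at most $28\delta$. There are $O(\delta^{-1/2})$ classes with $\|h\|\le\delta^{-\kappa}$. By the Borel--Cantelli lemma, the set
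$$E_1=E_0\cup\limsup_{n\to\infty}\bigcup_{\|h\|\le2^{n\kappa}}B(h,2^{-n})$$
is null.

Let $\theta\notin E_1$, and take $m$ from Lemma \ref{measure.lem}. Lemma \ref{return.lem} gives (i). Suppose that $r$ is small and $\mu(I(z,r))>0$, and choose $n$ with $2^{-n-1}<C_0r\le2^{-n}$. The class $h$ from Lemma \ref{return.lem} satisfies $\theta\in B(h,2^{-n})$. Therefore
$$2^{n\kappa}<\|h\|\le C\big(1+1/\mu(I(z,r))\big),$$
which proves (ii).

By Lemma \ref{passage.lem}(ii), $m$-almost every point of $A_k$ lies on a finite passage through $U$. For large $k$, that passage has already crossed one of the arcs in Lemma \ref{passage.lem}(iii). By Lemma \ref{passage.lem}(i), it follows that
$$m(A_k)\le C\sum_j\mu\big(I(z_j,Ce^{-ck})\big)\le Ce^{-c\kappa k}.$$
The set $K$ stays away from sinks and sources, so $K\setminus U$ is compact. Summing over $k$ gives (iii).
\end{proof}

\subsection{Invariant measures and closed curves}
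In the next two proofs, $z_0$ is a point of the recurrent orbit. We put $L=\{\eta\le k_1\}$, where $k_1\ge k_0+1$ is so large that $K\setminus U\subset L$ and $z_0$ is an interior point of $L$.

\begin{proof}[Proof of Lemma \ref{measure.lem}]
Closed orbits are hyperbolic. A forward orbit that accumulates on one of them converges to it, so $K$ contains no closed orbit.

Let $n(T)$ be the time that $\varphi^t_\theta(z_0)$ spends in $L$ for $0\le t\le T$. By recurrence, $n(T)\to\infty$. Let $m_T$ be the time measure on this orbit segment, divided by $n(T)$. Each complete passage through $U$ that reaches depth $k_1$ spends time at least one in $L$. Lemma \ref{passage.lem}(i) therefore shows that $m_T(A_k)$ stays bounded for each $k\ge k_1$. A subsequence converges vaguely to an invariant Radon measure $m$ on $K$, and $m(L)\ge1$. Since
$$\int V_\theta f\,dm_T=\frac{f(\varphi^T_\theta(z_0))-f(z_0)}{n(T)}\longrightarrow0,$$
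condition \eqref{closed.eq} holds.

On an orbit of positive mass, $m$ is a multiple of arc length. Such an orbit is not closed and has finite length in each compact subset of $M$. It therefore tends to $Z$ in both directions. As it lies in $K$, it is a saddle connection, which is impossible.
\end{proof}

\begin{proof}[Proof of Lemma \ref{return.lem}]
For $x\in I$, let $R(x)\in(r_0,\infty]$ be the first return time to $I$, and let $l(x)$ be the time spent in $L$ before $R(x)$. The map $(x,t)\mapsto\varphi_\theta^t(x)$ is injective on $\{0\le t<R(x)\}$. Hence $\int_I l\,d\mu\le m(L)$, and $l\le m(L)/\mu(I)$ on a set of positive $\mu$-measure.

Since $\mu$ has no atoms, we can choose $x\in K$ in this set with two more properties. It lies on none of the orbits in Lemma \ref{passage.lem}(ii), and every nondegenerate subarc of $I$ with endpoint $x$ has positive measure. The orbit of $x$ is outside $U$ at arbitrarily large times, so it spends infinite time in $L$. Thus $R(x)<\infty$. The return point $x'$ differs from $x$, because $K$ contains no closed orbit.

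Write $x=\Psi_z(s,0)$ and $x'=\Psi_z(s',0)$. Follow the orbit from $x$ to $\Psi_z(s',-r_0)$, and close it by the image of the straight segment from $(s',-r_0)$ to $(s,0)$. Since $|s-s'|\le2r$, the resulting curve is $C_0r$-tangent to $V_\theta$. Its class satisfies $|\chi_m(h)|=\mu([x,x'])>0$. The forms $\beta_j$ are supported in $L$, so $\|h\|\le C(l(x)+1)$.
\end{proof}

\subsection{Saddles and closed orbits}
It remains to check the two standard lemmas.

\begin{proof}[Proof of Lemma \ref{ks.lem}]
In case (D), the direction of a saddle connection, or of a closed leaf with multiplier one, is determined by the vertices and sides that it meets. So only countably many directions are excluded.

In case (V), use the original field and a smooth conformal metric on $S$. The linear part of $V$ at a zero has the form $\xi\mapsto\alpha\xi+\beta\bar\xi$. Its determinant $|\alpha|^2-|\beta|^2$ is unchanged by rotation. If the determinant is positive, then $\alpha\ne0$, and the trace $2\operatorname{Re}(e^{i\theta}\alpha)$ vanishes for only two angles.

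By the variational equation, the $\theta$-derivative of the normal displacement of an orbit segment is a positive multiple of
\begin{equation}\label{melnikov.eq}
\int|V|^2\exp\Big(-\int_0^t\operatorname{div}V_\theta\Big)dt>0,
\end{equation}
where the integrals are taken along the segment. Hence the fixed points $(x,\theta)$ of return maps are covered by countably many $C^1$ graphs $\theta=\vartheta(x)$. A closed orbit is nonhyperbolic exactly when $\vartheta'(x)=0$, and the critical values of $\vartheta$ form a null set.

For a saddle connection, the integral \eqref{melnikov.eq} over $\R$ is Melnikov's formula for the derivative of the distance between the two separatrices on a transversal. So this distance has isolated zeros. Countably many such distance functions account for all saddle connections.
\end{proof}

\begin{proof}[Proof of Lemma \ref{passage.lem}]
In case (V), rescaling the field changes time near a saddle by a bounded factor, so we may use the original field. In suitable real linear coordinates it has the form
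$$\dot x=\lambda_1x+o(|\xi|),\qquad\dot y=-\lambda_2y+o(|\xi|),\qquad\lambda_1,\lambda_2>0.$$
The function $Q=x^2-y^2$ satisfies $\dot Q\ge c|\xi|^2$ and $|Q|\le C|\xi|^2$ in $U$. This gives (i). The stable manifold theorem gives (ii).

Write the local stable manifold as $x=\phi(y)$, and put $u=x-\phi(y)$. The function $\dot u$ vanishes on that manifold, and its $x$-derivative is $\lambda_1+o(1)$. So $|u|$ grows exponentially along orbits in $U$. A segment needs time at least $c(k-k_0)$ to reach $A_k$, and hence it starts within $Ce^{-ck}$ of the local stable manifold. On each stable separatrix choose a point $z_j$ after which the depth stays above $k_0+2$. Following the segment for a bounded time gives (iii).

In case (D), orbits are straight lines in the coordinate $z$. Along a line, $\arg z$ varies by less than $\pi$, so we may use a branch on which it is bounded. On that branch, $\eta=c\log(1/|z|)+O(1)$, and the metric is a constant multiple of $|dz|/|z|$. This gives (i). Only the finitely many rays through the vertex stay in $U$, which is (ii). A line that reaches $A_k$ is within $Ce^{-ck}$ of a parallel incoming ray, which gives (iii).
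\end{proof}

\section{Short Curves That Avoid a Hole}\label{short.section}

We now turn the surgery into a statement about hyperbolic lengths. For $|\zeta|<1$, consider the Beltrami coefficient $-\zeta V/\overline V$ on $S$. It has norm $|\zeta|$ and depends holomorphically on $\zeta$. Given a two-point set $P\subset M$, let $X_P(\zeta)$ be the surface $S\setminus P$ with the resulting complex structure and its complete hyperbolic metric. Its area is $4\pi G$. The coefficient is $C^1$ on $M$, so the hyperbolic metric is a continuous Riemannian metric on $M\setminus P$.

Fix $\theta$, and for $0<\epsilon<1$ put
\begin{equation}\label{zeta.eq}
\zeta_\epsilon=\frac{1-\epsilon}{1+\epsilon}\,e^{2i\theta}.
\end{equation}
The form $dz-\zeta_\epsilon(V/\overline V)\,d\bar z$ multiplies $V_\theta$ by $1-|\zeta_\epsilon|$ and $iV_\theta$ by $1+|\zeta_\epsilon|$. So these two vectors are orthogonal on $X_P(\zeta_\epsilon)$, and the ratio of their lengths is $\epsilon$. The Dirichlet energy of a one-form $\sigma$ on $X_P(\zeta_\epsilon)$ is therefore
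\begin{equation}\label{energy.def}
{\mathcal E}_\epsilon(\sigma)=\int_M\big(\epsilon^{-1}\sigma(V_\theta)^2+\epsilon\,\sigma(iV_\theta)^2\big)\,dA.
\end{equation}

\begin{thm}\label{short.thm}
Let $\theta$ and $K$ be as in Theorem \ref{surgery.thm}. Let $D\subset M\setminus K$ be a closed coordinate disc, and let $P$ consist of two interior points of $D$. For all small $\epsilon$ there is a simple closed curve $\gamma_\epsilon\subset S\setminus D$, homologically nontrivial in $S$, such that
$$\ell_{X_P(\zeta_\epsilon)}(\gamma_\epsilon)\le C\epsilon^{\kappa/2}\,\ell_{X_P(0)}(\gamma_\epsilon).$$
\end{thm}

Take $m$ from Theorem \ref{surgery.thm}. After scaling $m$, fix a class $h$ with $\chi_m(h)=2$. The curves will be level curves of the following form.

\begin{lem}\label{energy.lem}
For all small $\epsilon$ there is a smooth closed one-form $\sigma$ on $S$, with rational periods and vanishing on $D$, such that
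$$\int_h\sigma\ge1\quad\text{and}\quad{\mathcal E}_\epsilon(\sigma)\le C\epsilon^\kappa.$$
\end{lem}

\begin{proof}[Proof of Theorem \ref{short.thm}]
Let $q$ be a positive integer for which $q\sigma$ has integer periods. Write $q\sigma=du$, with $u:S\to\R/\Z$ smooth. Measure lengths in the hyperbolic metric of $X_P(\zeta_\epsilon)$. The coarea formula and the Cauchy--Schwarz inequality give
$$\int_{\R/\Z}\operatorname{length}(u^{-1}(s))\,ds\le q\big(4\pi G\,{\mathcal E}_\epsilon(\sigma)\big)^{1/2}\le Cq\epsilon^{\kappa/2}.$$
The set $u(D\cup Z)$ is finite. So there is a regular level set $\Gamma$, disjoint from $D\cup Z$, of length at most $Cq\epsilon^{\kappa/2}$. It is a finite union of simple closed curves, and $|\Gamma\cdot h|=q\int_h\sigma\ge q$. Hence some component $\gamma_\epsilon$ has $\gamma_\epsilon\cdot h\ne0$ and length at most $C\epsilon^{\kappa/2}|\gamma_\epsilon\cdot h|$.

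Finally, $\gamma\cdot h$ is the integral over $\gamma$ of a fixed smooth closed form on $S$. That form is bounded in the metric of $X_P(0)$, so $|\gamma_\epsilon\cdot h|\le C\ell_{X_P(0)}(\gamma_\epsilon)$.
\end{proof}

We close the section by constructing $\sigma$.

\begin{proof}[Proof of Lemma \ref{energy.lem}]
Let $w(z)$ be the oscillation of a branch of $Y$ on the ball $B(z,\epsilon)\subset M$. This ball lies in $\Psi_z([-C\epsilon,C\epsilon]^2)$, so
$$w(z)\le\mu(I(z,C\epsilon))\le C\epsilon^{-1}m(B(z,C'\epsilon)).$$
By Theorem \ref{surgery.thm} and Fubini's theorem,
\begin{equation}\label{osc.eq}
\sup_M w\le C\epsilon^\kappa\quad\text{and}\quad\int_M w\,dA\le C\epsilon.
\end{equation}

Take a smooth function $\psi\ge0$ on $[0,\infty)$ that equals one near zero and has support in $[0,1)$. Put
$$Jf(z)=\int_M\psi\big(\dist(z,z')/\epsilon\big)f(z')\,dA(z').$$
Then $J1$ is comparable to $\epsilon^2$, and
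\begin{equation}\label{grad.eq}
|\nabla Jf(z)|\le C\epsilon\sup_{B(z,\epsilon)}|f|.
\end{equation}
If $f$ is constant along the orbit segments of a flow box around $z$, then for small $t$ a change of variables gives
$$Jf(\varphi_\theta^tz)=\int\psi\big(\dist(\varphi_\theta^tz,\varphi_\theta^tz')/\epsilon\big)f(z')\operatorname{Jac}\varphi_\theta^t(z')\,dA(z').$$
By \eqref{lipschitz.eq}, the $t$-derivative at zero of the distance is $O(\dist(z,z'))$, and that of the Jacobian is $O(1)$. So we gain a factor $\epsilon$ along the flow:
\begin{equation}\label{flowder.eq}
|V_\theta Jf(z)|\le C\epsilon^2\sup_{B(z,\epsilon)}|f|.
\end{equation}

Define $Y_\epsilon=JY/J1$ by means of local branches of $Y$. Then $\sigma_0=dY_\epsilon$ is a smooth closed form on $M$ with periods $\chi_m$. It vanishes near $D$ when $\epsilon$ is small. Apply \eqref{grad.eq} and \eqref{flowder.eq} to $f=1$ and to $f=Y-Y(z)$. This gives
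$$|\sigma_0(V_\theta)|\le Cw\quad\text{and}\quad|\sigma_0(iV_\theta)|\le C\epsilon^{-1}w.$$
By \eqref{energy.def} and \eqref{osc.eq},
$${\mathcal E}_\epsilon(\sigma_0)\le C\epsilon^{-1}\int_M w^2\,dA\le C\epsilon^\kappa.$$

Now keep $\epsilon$ fixed. Then ${\mathcal E}_\epsilon^{1/2}$ is equivalent to the conformally invariant $L^2$ norm of one-forms on $S$. Write $\sigma_0=\beta+df$, where $\beta$ is a smooth closed form on $S$ with periods $\chi_m$ that vanishes near $D$. The function $f$ is constant near $D$ and has finite Dirichlet integral on $M$. Points are removable, so $f\in W^{1,2}(S)$.

Approximate $f$ in $W^{1,2}$ by smooth functions that are constant on $D$. Make the periods of $\beta$ rational by adding a small combination of smooth closed forms that vanish on $D$. A sufficiently good approximation is the required form $\sigma$.
\end{proof}

\section{Trivial Recurrence in Maximal Invariant Sets}\label{trivial.section}

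The aim of this section is Theorem \ref{main1}. We need two facts about Kleinian groups.

Let $\Sigma=S\setminus P$. A {\em Kleinian surface group} is a discrete faithful representation $\rho:\pi_1(\Sigma)\to{\rm PSL}_2(\C)$ that sends the loops around the punctures to parabolic elements. An {\em accidental parabolic} is a nontrivial nonperipheral element with parabolic image. We write $\ell_\rho(\gamma)$ for the translation length of $\rho(\gamma)$. A curve is {\em essential} if it is nontrivial and nonperipheral.

\begin{thm}[Thurston \cite{thurston}, Bonahon \cite{bonahon}, Brock \cite{brock}]\label{tbb.thm}
Let $\rho_n\to\rho$ be a convergent sequence of Kleinian surface groups, and assume that $\rho$ has no accidental parabolic. Let $\gamma_n$ be essential simple closed curves and let $t_n>0$. Suppose that $t_n\gamma_n$ converges to a nonzero measured lamination $\lambda$, and that $t_n\ell_{\rho_n}(\gamma_n)\to0$. Then $i(\lambda,\gamma)>0$ for every essential simple closed curve $\gamma$.
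\end{thm}

This statement combines two results. By the continuity of the length function \cite{brock}, no component of $\lambda$ is realizable in the quotient manifold of $\rho$. By \cite{thurston, bonahon}, when there is no accidental parabolic, such a component is an ending lamination, and it meets every essential simple closed curve.

We apply the theorem in a Bers slice \cite{bers}. The Bers embedding sends $X_P(\zeta)$ to a point $\phi(\zeta)$ of a finite-dimensional space of quadratic differentials. The map $\phi$ is bounded and holomorphic on the unit disc. Each quadratic differential has a holonomy representation, which depends holomorphically on it. On the closure of the Bers slice, this representation is a Kleinian surface group. The representation $\rho_\zeta$ of $\phi(\zeta)$ is quasi-Fuchsian, and it satisfies Bers' inequality
\begin{equation}\label{bers.eq}
\ell_{\rho_\zeta}(\gamma)\le2\ell_{X_P(\zeta)}(\gamma).
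\end{equation}

\begin{lem}[cf. \cite{shiga}]\label{shiga.lem}
There is a null set $E_P$ such that, for $\theta\notin E_P$, the representations $\rho_{re^{2i\theta}}$ converge as $r\to1$ to a Kleinian surface group without accidental parabolics.
\end{lem}

\begin{proof}[Proof of Theorem \ref{main1}]
Fix a countable dense subset of $M$. Let $E$ be the union of $E_1$ and of the sets $E_P$, where $P$ runs over the pairs of points of this subset. Take $\theta$ outside the null set $E\cup(E+\pi)$.

Suppose that ${\mathcal S}_\theta(H)$ contains a nontrivially recurrent orbit. After replacing $\theta$ by $\theta+\pi$ if necessary, this orbit lies in its own $\omega$-limit set. Its closure $K$ misses $H$. Choose a closed coordinate disc $D\subset H\cap M$, and one of our pairs $P$ in its interior. The circle $\partial D$ has two punctures on one side and positive genus on the other, so it is essential in $\Sigma$.

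Let $\gamma_\epsilon$ be the curves of Theorem \ref{short.thm}. They are essential, being homologically nontrivial in $S$. Put $t_\epsilon=1/\ell_{X_P(0)}(\gamma_\epsilon)$. Measured laminations of length one on $X_P(0)$ form a compact set. So $t_\epsilon\gamma_\epsilon$ converges to some $\lambda\ne0$ along a sequence $\epsilon\to0$. Each $\gamma_\epsilon$ avoids $D$, and hence
\begin{equation}\label{disjoint.eq}
i(\lambda,\partial D)=0.
\end{equation}
On the other hand, Theorem \ref{short.thm} and \eqref{bers.eq} give
$$t_\epsilon\,\ell_{\rho_{\zeta_\epsilon}}(\gamma_\epsilon)\le C\epsilon^{\kappa/2}\longrightarrow0.$$
By \eqref{zeta.eq} and Lemma \ref{shiga.lem}, the groups $\rho_{\zeta_\epsilon}$ converge to a group without accidental parabolics. Theorem \ref{tbb.thm} now contradicts \eqref{disjoint.eq}.
\end{proof}

For completeness we include the short proof of the lemma.

\begin{proof}[Proof of Lemma \ref{shiga.lem}]
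By Fatou's theorem, $\phi$ has radial limits almost everywhere, and they lie in the closure of the Bers slice. For each nontrivial nonperipheral $g\in\pi_1(\Sigma)$, the function
$$\zeta\longmapsto\operatorname{tr}^2\rho_\zeta(g)-4$$
is bounded and holomorphic, and it does not vanish in the disc. By the uniqueness theorem of F. and M. Riesz, its radial limit is nonzero almost everywhere. There are only countably many elements $g$.
\end{proof}

\section{Morse--Smale Flows and Minimal Flows}\label{ms.section}

We now derive Theorems \ref{main2}--\ref{main4}. The step from recurrent orbits to all orbits uses the following lemma.

\begin{lem}\label{limit.lem}
Let $\theta\notin E_0$. Let $F$ be a nonempty closed invariant subset of $M$ that stays away from the sinks and sources. Then $F$ contains a closed orbit or a nontrivially recurrent orbit.
\end{lem}

\begin{proof}[Proof of Theorems \ref{main2} and \ref{main4}]
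Take $\theta\notin E_0$ for which the conclusion of Theorem \ref{main1} holds. Thus every nontrivially recurrent orbit is dense.

Consider a half-orbit that does not tend to a point of $Z$. Its limit set $\Omega$ is connected, meets $M$, and contains no sink or source. By Lemma \ref{limit.lem}, $\Omega$ contains a closed orbit or a dense orbit. In the first case, hyperbolicity shows that $\Omega$ is that closed orbit. In the second case, $\Omega=S$.

Suppose that a nontrivially recurrent orbit exists. It is dense, so there is no sink, source or closed orbit. Then $\Omega=S$ for every half-orbit as above, and $V_\theta$ is minimal.

Suppose that no such orbit exists. Then every limit set is a point of $Z$ or a closed orbit. Each closed orbit avoids fixed neighborhoods of the sinks and sources and is not contained in $U$. So all closed orbits meet one compact subset of $M$. If there were infinitely many, the accumulation set in $M$ of a sequence of distinct ones would satisfy the hypothesis of Lemma \ref{limit.lem}. It would then contain a closed orbit that is not isolated, contrary to hyperbolicity. So $V_\theta$ is Morse--Smale.

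This proves (I) and (IV). A zero that is not a saddle is a sink or a source for every $\theta\notin E_0$, and (II) follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main3}]
In the space of $C^1$ vector fields, let ${\mathcal N}$ be the set of fields with a hyperbolic sink, source or closed orbit, and let ${\mathcal M}$ be the set of Morse--Smale fields. Both sets are open, the second by \cite{peixoto}. So ${\mathcal N}\setminus{\mathcal M}$ is a countable union of closed sets $F_j$. For each $j$, the measure of $\{a:V^a\in F_j\}$ is an upper semicontinuous function of the family. Hence the families that satisfy (III) form a $G_\delta$ set.

To prove density, approximate a given family by a smooth family that is transverse to the zero section. By Sard's theorem, $V^a$ has nondegenerate zeros for almost every $a$. No field in ${\mathcal N}$ is minimal. So Theorem \ref{main2} and Fubini's theorem show that the Borel set
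$$\{(a,\theta):e^{i\theta}V^a\in{\mathcal N}\setminus{\mathcal M}\}$$
is null. Thus the family $(e^{i\theta}V^a)_a$ satisfies (III) for almost every $\theta$, and in particular for arbitrarily small $\theta$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{limit.lem}]
By Lemma \ref{passage.lem}(i), an orbit contained in $U$ would be a saddle connection. So every orbit in $F$ meets the compact set $F\setminus U$. Zorn's lemma then gives a minimal nonempty closed invariant subset $F'\subset F$. An orbit in $F'$ is not a saddle connection, so one of its two limit sets meets $M$. By minimality, that limit set contains $F'$. Hence the orbit is closed or nontrivially recurrent.
\end{proof}

\appendix

\section{Piecewise linear transformations with black holes}\label{pl.appendix}

Off its black hole, the transformation studied in \cite{daisun} induces an injective piecewise translation of a circle with two branches. The next result allows any number of branches and arbitrary positive slopes. Unlike \cite{npr}, it assumes no contraction.

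\begin{thm}
Let $\Delta\subset\T=\R/\Z$ be a finite union of disjoint half-open arcs. Let $f:\Delta\to\T$ be injective, and affine with positive slope on each arc. Assume that $\Delta\ne\T$ or $f(\Delta)\ne\T$. Then, for almost every $\tau$, the map $f+\tau$ has finitely many periodic orbits, and every forward orbit that stays in $\Delta$ converges to one of them.
\end{thm}

\begin{proof}
We first extend $f$ to a piecewise affine bijection $F$ of a union of circles, with positive slopes. If $\Delta\ne\T$, add a circle $\T_+$. Map it onto one half of itself, and map $\T\setminus\Delta$ onto the other half. If $f(\Delta)\ne\T$, add a circle $\T_-$. Map one half of it onto $\T_-$, and map the other half onto $\T\setminus f(\Delta)$.

Over each circle take a cylinder of height one, and glue the tops to the bottoms by $F$. The result is a connected dilation surface, whose vertices include all endpoints of the arcs. In the direction $(\tau,1)$, the return map to the tops is $F+\tau$. Forward orbits cannot leave $\T_+$, and backward orbits cannot leave $\T_-$. So no such direction is minimal, and by Theorem \ref{main4} almost all of them are Morse--Smale.

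In a Morse--Smale direction there is no saddle connection, so an orbit of $f+\tau$ meets a vertex at most once. After that time it is the return sequence of a half-orbit of the flow. This half-orbit converges to one of the finitely many closed leaves.
\end{proof}

\begin{thebibliography}{99}

\bibitem{arnold61} V. I. Arnold, Small denominators I: Mappings of the circle onto itself, {\em Izv. Akad. Nauk SSSR Ser. Mat.} {\bf 25} (1961), 21--86.

\bibitem{arnold83} V. I. Arnold, {\em Geometrical Methods in the Theory of Ordinary Differential Equations}, Springer, 1983.

\bibitem{bers} L. Bers, On boundaries of Teichm\"uller spaces and on Kleinian groups I, {\em Ann. of Math.} {\bf 91} (1970), 570--600.

\bibitem{bonahon} F. Bonahon, Bouts des vari\'et\'es hyperboliques de dimension 3, {\em Ann. of Math.} {\bf 124} (1986), 71--158.

\bibitem{bfg} A. Boulanger, C. Fougeron and S. Ghazouani, Cascades in the dynamics of affine interval exchange maps, {\em Ergodic Theory Dynam. Systems} {\bf 40} (2020), 2073--2097.

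\bibitem{boyd} C. Boyd, On the structure of the family of Cherry fields on the torus, {\em Ergodic Theory Dynam. Systems} {\bf 5} (1985), 27--46.

\bibitem{brock} J. F. Brock, Continuity of Thurston's length function, {\em Geom. Funct. Anal.} {\bf 10} (2000), 741--797.

\bibitem{buffgoncharuk} X. Buff and N. Goncharuk, Complex rotation numbers, {\em J. Mod. Dyn.} {\bf 9} (2015), 169--190.

\bibitem{cherry} T. M. Cherry, Analytic quasi-periodic curves of discontinuous type on a torus, {\em Proc. London Math. Soc.} {\bf 44} (1938), 175--215.

\bibitem{daisun} X.-R. Dai and Q. Sun, The $abc$-problem for Gabor systems, {\em Mem. Amer. Math. Soc.} {\bf 244} (2016), no. 1152; arXiv:1304.7750.

\bibitem{duff} G. F. D. Duff, Limit-cycles and rotated vector fields, {\em Ann. of Math.} {\bf 57} (1953), 15--31.

\bibitem{ghazouani} S. Ghazouani, Teichm\"uller dynamics, dilation tori and piecewise affine circle homeomorphisms, {\em Comm. Math. Phys.} {\bf 383} (2021), 201--222.

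\bibitem{herman} M. R. Herman, Mesure de Lebesgue et nombre de rotation, in {\em Geometry and Topology}, Lecture Notes in Math. {\bf 597}, Springer, 1977, 271--293.

\bibitem{kachkachi} A. Kachkachi, Rotation number for a homogeneous vector field in $\mathbf C^2$, arXiv:2605.26342.

\bibitem{katok} A. B. Katok, Invariant measures of flows on orientable surfaces, {\em Dokl. Akad. Nauk SSSR} {\bf 211} (1973), 775--778.

\bibitem{mmy} S. Marmi, P. Moussa and J.-C. Yoccoz, Affine interval exchange maps with a wandering interval, {\em Proc. London Math. Soc.} {\bf 100} (2010), 639--669.

\bibitem{npr} A. Nogueira, B. Pires and R. A. Rosales, Asymptotically periodic piecewise contractions of the interval, {\em Nonlinearity} {\bf 27} (2014), 1603--1610.

\bibitem{palis} J. Palis, A global view of dynamics and a conjecture on the denseness of finitude of attractors, {\em Ast\'erisque} {\bf 261} (2000), 335--347.

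\bibitem{peixoto} M. M. Peixoto, Structural stability on two-dimensional manifolds, {\em Topology} {\bf 1} (1962), 101--120.

\bibitem{schwartzman} S. Schwartzman, Asymptotic cycles, {\em Ann. of Math.} {\bf 66} (1957), 270--284.

\bibitem{shiga} H. Shiga, On analytic and geometric properties of Teichm\"uller spaces, {\em J. Math. Kyoto Univ.} {\bf 24} (1984), 441--452.

\bibitem{swiatek} G. \'Swi\c atek, Endpoints of rotation intervals for maps of the circle, {\em Ergodic Theory Dynam. Systems} {\bf 9} (1989), 173--190.

\bibitem{thurston} W. P. Thurston, {\em The Geometry and Topology of Three-Manifolds}, Princeton lecture notes, 1979, Chapters 8 and 9.

\bibitem{veerman} J. J. P. Veerman, Irrational rotation numbers, {\em Nonlinearity} {\bf 2} (1989), 419--428.

\end{thebibliography}

\end{document}
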